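\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{center}
{\Large\bf Complete embedded surfaces\\[2mm] of negative curvature in a ball}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every compact embedded surface of negative Gaussian curvature in $\R^3$ can be made complete by an arbitrarily small change near its boundary, keeping it embedded and negatively curved. In particular, there is a Jordan curve spanned by a complete embedded disk of negative curvature, so Hadamard's unboundedness conjecture fails even for embedded surfaces. Moreover, every open surface has a complete embedding of negative extrinsic curvature into any ball of $\R^3$, $\HH^3$ or $\Sp^3$.
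\end{abstract}

\section{Introduction.}

Completeness and negative curvature are hard to reconcile in a three-dimensional space. By the theorems of Hilbert \cite{Hi} and Efimov \cite{Ef}, the curvature of a complete surface in $\R^3$ is never bounded above by a negative constant. Results of this kind in other ambient spaces are due to Schlenker \cite{Sc} and, for constant curvature in $\HH^2\times\R$ and $\Sp^2\times\R$, to Aledo, Espinar and G\'alvez \cite{AEG}. If the bound holds only outside a compact set, then the surface is proper in $\R^3$, as shown by G\'alvez, Mart\'{\i}nez and Teruel \cite{GMT}.

All these theorems need the curvature to stay away from zero. The classical candidate for an obstruction depending only on its sign is the conjecture, going back to Hadamard \cite{Ha}, that a complete surface of negative curvature in $\R^3$ is unbounded. This is true when the curvature is bounded below \cite{JK}. On the other hand, Rozendorn \cite{Ro} built a complete bounded surface of infinite topology whose curvature is negative except at isolated points. Nadirashvili \cite{Na} disproved the conjecture for immersions by means of a minimal disk (see also \cite{CR}).

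Nadirashvili's disk necessarily intersects itself, since Colding and Minicozzi \cite{CM} proved that complete embedded minimal surfaces of finite topology are proper. This leaves the following problem, recorded in Ghomi's list \cite{Gh}: is there a complete \emph{embedded} surface of negative curvature in the unit ball of $\R^3$?

We will show that there is, and that such surfaces are abundant. Every compact embedded surface of negative curvature can be completed within an arbitrarily small neighbourhood of its boundary, and the result is bounded by Jordan curves. There is also no restriction on the topology. Thus, the theorem of Colding and Minicozzi has no analogue for negative curvature, not even for disks.

Section 2 fixes the notation and collects some elementary tools.

In Section 3 we work with graphs. Along a straight segment of its boundary, a negatively curved graph can be continued by tiny pleats which are very long to cross. At a corner between two segments we continue the pleats with a harmonic function, at the price of losing all control of the height. Hence, a polygonal boundary can be sealed by a barrier which stays close to the polygon and to finitely many straight lines.

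Section 4 contains the main step. After a perturbation, the part of the boundary which matters is polygonal. Since generic lines of $\R^3$ are disjoint, the barriers create no self-intersections. We cut them off with a sphere and repeat the process along lines tangent to that sphere.

In Section 5 we pass to the limit and obtain the main results, Theorems \ref{t1} and \ref{t2}.

Several ideas are borrowed. Our surfaces branch along a tree, as Rozendorn's does. Barriers made by complex approximation go back to Jorge and Xavier \cite{JX}. From Nadirashvili \cite{Na} we take the principle that a step of length $\ell$ tangent to a sphere increases the radius only by an amount of order $\ell^2$. Jordan boundaries were obtained for minimal immersions in \cite{MN,ADFL}, and our passage to the limit follows that pattern. The new ingredient is the concentration of the barrier along lines, which is what gives embeddedness.

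Our examples are not proper in the ball. Moreover, the method uses the projective flatness of the ambient space, so the problem is not settled here in $\HH^2\times\R$ or $\Sp^2\times\R$.

\section{Preliminaries.}

Smooth means $C^\infty$, arcs are simple, and compact domains have piecewise smooth boundary. We write $Z^\e$ for the open Euclidean $\e$-neighbourhood of a set $Z$.

A \emph{saddle surface} is a smooth embedded surface in $\R^3$, without boundary, whose Gaussian curvature is negative at every point. A \emph{piece} is a compact connected domain $S$ of a saddle surface $\Sigma$. We shrink $\Sigma$ around $S$ whenever convenient. A \emph{saddle function} on a subset of $\R^2$ is a smooth function $u$, defined near that subset, with $\det D^2u<0$. Its graph is a saddle surface.

Let $A\subset Z$ be nonempty compact sets. We denote by $Z[L]$ the set of points which can be joined to $A$ by a path in $Z$ of length at most $L$.

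\begin{lemma}\label{reach}
The set $Z[L]$ is compact. For every open set $W\supset Z[L]$ there exists $\e>0$ such that $Z'[L]\subset W$ for every compact set $Z'$ with $A\subset Z'\subset Z^\e$.
\end{lemma}
\begin{proof}
Take paths of length at most $L$ in $Z^{1/n}$ starting in $A$, parametrized on $[0,1]$ with constant speed. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a path in $Z$ of length at most $L$ starting in $A$. Both assertions follow.
\end{proof}

The following construction will be used twice. Let $S$ be a compact domain of a surface, $q$ a smooth point of $\partial S$ and $D>0$. In any neighbourhood of $q$ there is a smooth arc of length greater than $D$ which leaves $S$ transversally at $q$ and does not meet $S$ again. Attach to $S$ a thin strip along this arc. We call the strip a \emph{finger}, and its free short side the \emph{tip}. By Lemma \ref{reach}, if the finger is thin enough, every path from $S$ to the tip in the enlarged domain has length greater than $D$.

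For each $\eta>0$ fix a smooth function $\chi_\eta:\R\to[0,1]$ which vanishes near $(-\infty,0]$, equals $1$ on $[\eta,\infty)$ and satisfies
\begin{equation}\label{cut}
|t\,\chi_\eta'(t)|\le\eta,\qquad |t^2\chi_\eta''(t)|\le\eta.
\end{equation}
A slowly varying function of $\log t$ will do. Such cut-off functions are standard for open differential relations, see \cite{BH}.

\begin{lemma}\label{glue}
Let $u,v$ be saddle functions near a smooth compact arc $\gamma$, with $u=v$ and $du=dv$ at the points of $\gamma$. Let $(s,t)$ be tubular coordinates with $\gamma=\{t=0\}$. Then $v+\chi_\eta(t)(u-v)$ is a saddle function on $\{0\le t\le\eta\}$ for all small $\eta$.
\end{lemma}
\begin{proof}
The function $f=u-v$ satisfies $f=O(t^2)$ and $df=O(t)$. So, by (\ref{cut}), the Hessian in question is $D^2v+\chi_\eta D^2f+O(\eta)$. Along $\gamma$ the matrix $D^2f$ annihilates the tangent vector and has rank at most one. Hence $\det(D^2v+\theta D^2f)$ is affine in $\theta$ there. It is negative for $\theta=0,1$, and thus for $\theta\in[0,1]$. We conclude by compactness.
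\end{proof}

Finally, we recall Lavrentiev's theorem, a case of Mergelyan's theorem \cite[Theorem 20.5]{Ru}: \emph{if a compact set $T\subset\mathbb{C}$ has empty interior and connected complement, then every continuous complex function on $T$ is a uniform limit of holomorphic polynomials.}

\section{Saddle graphs which are long to cross.}

We start with the pleats along a straight segment.

\begin{lemma}\label{pleats}
Let $u$ be a saddle function near $[a,b]\times\{0\}$ with $u(x,0)=0$. Let $h>0$ and $n\in\mathbb{N}$. For every small $w>0$ there exist a saddle function $v$ on $[a,b]\times[0,w]$ and numbers $0<y_1<\dots<y_n<w$ such that $v=u$ near $y=0$ and
$$
|v|<3h,\qquad (-1)^i\,v(x,y_i)>h\quad\mbox{for } x\in[a,b],\ 1\le i\le n.
$$
\end{lemma}
\begin{proof}
Since $u_{xx}(x,0)=0$, the function $u_{xy}(x,0)$ does not vanish. Let $k=\pm1$ be its sign. Put $f=kxy-u$ and $v_0=u+\chi(y)f$, where $\chi=\chi_\eta$ and $\eta=w/2$. The functions $f$, $f_x$ and $u_{xx}$ are $O(y)$. Therefore, for $0<y\le\eta$,
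$$
(v_0)_{xx}=O(y),\qquad (v_0)_{yy}=O(1+\eta/y),
$$
$$
(v_0)_{xy}=(1-\chi)\,u_{xy}+\chi\,k+O(\eta).
$$
The product of the first two terms is $O(\eta)$, while the third is bounded away from zero. So, for small $w$, $v_0$ is a saddle function with $|v_0|<h$, and $v_0=kxy$ for $y\ge w/2$.

Choose $y_1<\dots<y_n$ in $(w/2,w)$ and a smooth function $g$ supported in this interval, with $|g|\le2h$ and $g(y_i)=2(-1)^ih$. The Hessian determinant of $kxy+g(y)$ is $-1$, whatever $g$ is. Thus $v=v_0+g(y)$ is as required.
\end{proof}

The next result prescribes, approximately, the values of a saddle extension along finitely many arcs. It gives no bound between the arcs.

\begin{lemma}\label{harm}
Let $\Delta\subset\R^2$ be a compact Jordan domain, divided into two compact Jordan domains $\Delta^-$, $\Delta^+$ by a smooth arc $\gamma$ transversal to $\partial\Delta$. Let $u$ be a saddle function on $\Delta^-$. Let $c_1,\dots,c_m\subset\Delta^+$ be disjoint smooth arcs, each meeting $\gamma$ exactly at its initial point $\zeta_i$, and let $\varphi_i$ be a smooth function on $c_i$ with $\varphi_i(\zeta_i)=u(\zeta_i)$.

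Then, for every $\e>0$, there exists a saddle function $\tilde u$ on $\Delta$ such that $\tilde u=u$ on $\Delta^-\setminus\gamma^\e$, $|\tilde u-u|<\e$ on $\Delta^-$, and $|\tilde u-\varphi_i|<\e$ on $c_i$.
\end{lemma}
\begin{proof}
Prolong $\gamma$ slightly beyond $\Delta$ and consider the tree $T=\gamma\cup c_1\cup\dots\cup c_m$. Put $\zeta=x+iy$. For a function on an arc, a prime will denote the derivative $d/d\zeta$ along that arc.

On $\gamma$ let $G=u_x-iu_y$. Then $du=\operatorname{Re}(G\,d\zeta)$, and $G'\neq0$ because $D^2u$ is invertible. We extend $G$ smoothly to each $c_i$ in such a way that $G,G',G''$ are continuous on $T$, $G'$ never vanishes, and
\begin{equation}\label{L1}
\int_{c_i}|G-\varphi_i'|\,|d\zeta|<\e/2.
\end{equation}
This is possible because the condition $G'\ne0$ only says that $G|_{c_i}$ is a regular plane curve. Indeed, approximate the plane curve $\varphi_i'$ uniformly by a regular one, and precede it by a regular curve with the prescribed initial $2$-jet, run through in a very short time.

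By Lavrentiev's theorem there are polynomials $p_j$ converging uniformly on $T$ to $G''/G'$. Fix $\zeta_0\in\gamma$ and define entire functions $F_j$ by
$$
F_j''(\zeta)=G'(\zeta_0)\exp\int_{\zeta_0}^\zeta p_j,\qquad F_j'(\zeta_0)=G(\zeta_0),\qquad F_j(\zeta_0)=u(\zeta_0).
$$
Then $v_j=\operatorname{Re}F_j$ is a saddle function on $\R^2$, since $\det D^2v_j=-|F_j''|^2$. Integrating along $T$, we see that $F_j',F_j'',F_j'''$ converge uniformly on $T$ to $G,G',G''$. Hence, along $\gamma$, we have $v_j\to u$ and $\nabla v_j\to\nabla u$, both with two tangential derivatives. Besides, from (\ref{L1}), $|v_j-\varphi_i|<\e$ on $c_i$ for large $j$.

Take tubular coordinates $(s,t)$ around $\gamma$, with $t\ge0$ on the side of $\Delta^-$. Let $\xi(t)$ be a fixed cut-off function of small support which equals $1$ near $0$, and put
$$
u_j=u+\xi(t)\,\big[(v_j-u)(s,0)+t\,\partial_t(v_j-u)(s,0)\big].
$$
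Then $u_j\to u$ in $C^2(\Delta^-)$. Fix $j$ large, so that $u_j$ is a saddle function. It has the same $1$-jet as $v_j$ along $\gamma$. Define $\tilde u=v_j$ on $\Delta^+$, $\tilde u=v_j+\chi_\eta(t)(u_j-v_j)$ for $0\le t\le\eta$, and $\tilde u=u_j$ on the rest of $\Delta^-$. By Lemma \ref{glue}, this function has the stated properties when $\eta$ is small.
\end{proof}

Combining both lemmas, we obtain the barrier on which the paper rests.

\begin{proposition}\label{barrier}
Let $\Omega\subset\R^2$ be a compact domain and $P\subset\partial\Omega$ a polygonal arc with vertices $V_0,\dots,V_m$, no two consecutive edges being collinear. Let $u$ be a saddle function on $\Omega$ which is affine on each edge of $P$, and let $D>0$.

For every small $\e>0$ there exist a compact Jordan domain $R\subset P^\e$ and a saddle function $\tilde u$ on $\Omega\cup R$, equal to $u$ on $\Omega$, such that:
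\begin{enumerate}
\item[(a)] $R\cap\Omega$ is a subarc $P'$ of $P$, and $\partial R$ consists of $P'$, two lateral segments within distance $\e$ of $V_0$ and $V_m$, and an outer arc $\beta$;
\item[(b)] $|\tilde u-u|<\e$ outside the disks of radius $\e$ centered at $V_1,\dots,V_{m-1}$;
\item[(c)] every path in $R$ from $P'$ to $\beta$ lifts to a path of length greater than $D$ in the graph of $\tilde u$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that the $\e$-disks around the vertices are disjoint, and that those around $V_1,\dots,V_{m-1}$ meet $\Omega$ in sectors.

\medskip\noindent\textbf{1.} \emph{The edges.} Remove a segment of length $\e/2$ from both ends of $[V_{k-1},V_k]$. On what remains, erect outside $\Omega$ a rectangle $Q_k$ of small height $w$. Let $\lambda_k$ be an affine function on $\R^2$ which agrees with $u$ on this edge. Put $h=\e/4$ and choose $n$ with
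\begin{equation}\label{many}
2h(n-1)>D\sqrt{1+|\nabla\lambda_k|^2},\qquad k=1,\dots,m.
\end{equation}
Apply Lemma \ref{pleats} to each $u-\lambda_k$. For small $w$, we get a saddle function $u_1$ near $\Omega\cup Q_1\cup\dots\cup Q_m$, with $u_1=u$ near $\Omega$ and $|u_1-u|<\e$. Moreover, $Q_k$ is crossed by $n$ consecutive segments $\sigma_{k,1},\dots,\sigma_{k,n}$ parallel to its base, and
\begin{equation}\label{sign}
(-1)^i(u_1-\lambda_k)>h\qquad\mbox{on }\sigma_{k,i}.
\end{equation}

\noindent\textbf{2.} \emph{The corners.} For $0<k<m$, let $H_k$ be the hexagon filling the gap between $Q_k$ and $Q_{k+1}$. Its inner boundary is formed by a short side of each rectangle and the part of $P$ between them. Its outer boundary is obtained by prolonging the top sides of the two rectangles until they meet. Attach a finger to the outer boundary, inside the $\e$-disk around $V_k$ and away from $\Omega$ and the rectangles. Call the resulting Jordan domain $\Delta_k$, and the tip $\tau_k$. We define $R$ as the union of all the $Q_k$ and $\Delta_k$, and denote by $\tau_0,\tau_m$ the free short sides of $Q_1,Q_m$. Then (a) holds.

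Choose a smooth arc $\gamma_k$ crossing $H_k$ close to, but disjoint from, its inner boundary, with ends on the outer boundary. It divides $\Delta_k$ into a thin part $\Delta_k^-$, on which $u_1$ is defined, and a part $\Delta_k^+$ containing the finger. If $\Delta_k^-$ is thin enough, the $2n$ segments $\sigma_{k,i}$, $\sigma_{k+1,i}$ can be prolonged to $\gamma_k$ keeping them disjoint and keeping (\ref{sign}).

Continue them to $\tau_k$ by $2n$ disjoint smooth arcs through the interior of the Jordan domain $\Delta_k^+$. On the arc which continues $\sigma_{l,i}$, $l\in\{k,k+1\}$, prescribe the function $\lambda_l+\mbox{const}$ that agrees with $u_1$ at its initial point. Now apply Lemma \ref{harm} in each $\Delta_k$, with a sufficiently small error. We obtain a saddle function $\tilde u$ on $\Omega\cup R$ which satisfies (b), and which satisfies (\ref{sign}) along the whole of the continued curves $\sigma_{k,i}$.

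\medskip\noindent\textbf{3.} \emph{The length.} The outer arc is $\beta=\beta_1\cup\tau_1\cup\dots\cup\tau_{m-1}\cup\beta_m$, where $\beta_k$ runs from $\tau_{k-1}$ to $\tau_k$ and contains the top of $Q_k$. A path in $R$ from $P'$ to a tip runs through a finger, so its length exceeds $D$ already in the plane.

Consider a path from $P'$ to $\beta_k$. The curves $\sigma_{k,1},\dots,\sigma_{k,n}$ are disjoint crosscuts of $R$ joining $\tau_{k-1}$ to $\tau_k$. Each separates $P'$ from $\beta_k$, and they are nested in this order, as one sees in $Q_k$. So the path meets them successively. By (\ref{sign}), the affine function $z-\lambda_k(x,y)$ has variation at least $2h(n-1)$ along the lifted path. Thus (c) follows from (\ref{many}).
\end{proof}

\section{Moving the boundary away.}

In this section we fix $D>0$ and a nonempty compact set $A$, contained in the interior of all the pieces considered. For a piece $S$, let $d(S)$ be the intrinsic distance from $A$ to $\partial S$, and let
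$$
\Gamma(S)=S[D]\cap\partial S.
$$
Observe that $d(S)>L$ if and only if $S[L]\cap\partial S=\emptyset$. Our aim is to make the compact set $\Gamma(S)$ empty.

First, we need straight segments on the surface. A \emph{staircase} of mesh $\delta$ is an arc made of edges of the lattice $\delta\mathbb{Z}^2$ which are alternately horizontal and vertical.

\begin{lemma}\label{straight}
Let $\psi(s,t)$ be a parametrization of part of a saddle surface by asymptotic coordinates, and fix a compact subset of its domain. For every staircase of small mesh $\delta$ in this subset there exists a smooth map $Y$ into $\R^3$, supported within distance $2\delta$ of the staircase, such that $\|Y\|_{C^1}=O(\delta)$, the immersion $\psi+Y$ has negative curvature, and $\psi+Y$ is affine on each edge.
\end{lemma}
\begin{proof}
Let $v=(s_0,t_0)$ be a vertex. For $|s-s_0|\le\delta$, let $a_v(s)$ be the affine interpolant of $\psi(\cdot,t_0)$ between the ends of the horizontal edge at $v$, minus $\psi(s,t_0)$. Define $b_v(t)$ in the same way with the vertical edge. If one of the edges is missing, the corresponding function is zero. Take a smooth function $\xi$ supported in $(-1,1)$ with $\xi(x)+\xi(x-1)=1$ on $[0,1]$, and put
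$$
Y=\sum_vY_v,\qquad Y_v=\xi\Big(\frac{s-s_0}{\delta}\Big)\,\xi\Big(\frac{t-t_0}{\delta}\Big)\,\big(a_v(s)+b_v(t)\big).
$$
On a horizontal edge $[v,v']$ only $Y_v$ and $Y_{v'}$ contribute. There $b_v=b_{v'}=0$ and $a_v=a_{v'}$, so $\psi+Y=\psi+a_v$ is affine. The same holds on vertical edges.

Since $a_v$ vanishes at two points at distance $\delta$ and $a_v''=-\psi_{ss}$, its $j$-th derivative is $O(\delta^{2-j})$ for $j=0,1,2$. Let $N$ be the unit normal. We have $\langle\psi_{ss},N\rangle=0$, so $\langle a_v'',N(v)\rangle=O(\delta)$, and the $j$-th derivative of $\langle a_v,N(v)\rangle$ is $O(\delta^{3-j})$. The same estimates hold for $b_v$. At most four terms of the sum are nonzero at any point, and $N=N(v)+O(\delta)$ on the support of $Y_v$. Therefore
$$
\|Y\|_{C^1}=O(\delta),\qquad D^2Y=O(1),\qquad\langle D^2Y,N\rangle=O(\delta).
$$
It follows that the unit normal and the second fundamental form change by $O(\delta)$.
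\end{proof}

We say that a piece $S\subset\Sigma$ is \emph{prepared} if we are given finitely many disjoint polygonal arcs $P_j\subset\partial S$, without collinear consecutive edges, together with directions $d_j$ and closed balls $B_j$, such that:
\begin{enumerate}
\item[(P1)] $\Gamma(S)$ lies in the union of the $P_j$ and contains none of their end points;
\item[(P2)] $P_j\subset\Int B_j$, and a neighbourhood of $P_j$ in $\Sigma$ is a smooth graph in the direction $d_j$;
\item[(P3)] for each inner vertex $V$ of $P_j$, the chord $I_V$ of $B_j$ through $V$ with direction $d_j$ meets $S$ only at $V$, and all these chords, for all $j$, are pairwise disjoint.
\end{enumerate}
We denote by $Z_j$ the union of $P_j$ and its chords. These compact sets are pairwise disjoint, and $Z_j\cap S=P_j$.

A segment $I$ is called \emph{free at} $p\in S$ if $p$ is an interior point of $I$, $I$ is transversal to $T_p\Sigma$, and $I\cap S=\{p\}$.

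\begin{proposition}\label{prepare}
Let $S$ be a piece. Suppose that for each $p\in\Gamma(S)$ we are given a closed ball $B_p$ and a chord $I_p$ of it which is free at $p$. Then, for every $\e>0$, there exists a prepared piece $S_1$ such that:
\begin{enumerate}
\item[(a)] there is a homeomorphism $S\to S_1$ which moves points by less than $\e$ and is the identity outside $\Gamma(S)^\e$;
\item[(b)] for each $j$ there is $p\in\Gamma(S)$ such that $B_j=B_p$, the arc $P_j$ is within $\e$ of $p$, and the ends of its chords are within $\e$ of the ends of $I_p$.
\end{enumerate}
If $d(S)>L$ and $\e$ is small, then $d(S_1)>L$.
\end{proposition}
\begin{proof}
The last assertion follows from (a) and Lemma \ref{reach}. Let $\rho>0$ be a small number, to be fixed in the third step.

\medskip\noindent\textbf{1.} \emph{Short arcs.} Divide $\partial S$, at smooth points, into arcs of diameter less than $\rho$. At each division point lying in $\Gamma(S)$ attach a finger in $\Sigma$ of diameter less than $\rho$, the fingers being disjoint. Call the new piece $S'$.

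Apply Lemma \ref{reach} to the union of $S$ and the central arcs of the fingers. If the fingers are thin, then $\Gamma(S')\subset\Gamma(S)^{2\rho}$, and $\Gamma(S')$ misses the tips and the remaining division points. Hence there are disjoint compact arcs $c_j\subset\partial S'$ of diameter less than $3\rho$, each meeting $\Gamma(S')$, whose interiors cover $\Gamma(S')$. For small $\rho$, each $c_j$ lies in a chart of asymptotic coordinates.

\medskip\noindent\textbf{2.} \emph{Polygonal arcs.} By an arbitrarily small homeomorphism of $\Sigma$, supported near $c_j$ and keeping the boundary piecewise smooth, we can take $c_j$ to a staircase of arbitrarily small mesh. To see this, first make a slightly longer arc polygonal in the chart, with rational vertices and edges parallel to $(1,\pm1)$. For a small $\delta$ such that the vertices lie in $2\delta\mathbb{Z}^2$, replace each diagonal step of the lattice by a horizontal step followed by a vertical one. The resulting path is simple, also at the corners of the polygon.

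Let $S''\subset\Sigma$ be the image of $S'$. Lemma \ref{straight} gives an embedding $\Psi:\Sigma\to\R^3$ of negative curvature which takes the staircases to polygonal arcs $P_j$. It is arbitrarily $C^1$-close to the inclusion and equal to it away from the $c_j$. Put $S_1=\Psi(S'')$.

The closure of $\partial S'\setminus\bigcup c_j$ is disjoint from $S'[D]$. So, by Lemma \ref{reach}, (P1) holds if the changes made in this step are small enough. For small $\rho$, (a) also holds.

\medskip\noindent\textbf{3.} \emph{Directions.} Given $p\in\Gamma(S)$, take a closed disk $\mathcal D_p\subset\Sigma$ around $p$ which projects diffeomorphically along $I_p$. Since $I_p\cap S=\{p\}$, compactness gives $\rho_p\in(0,\e)$, smaller than the distance from $p$ to $\partial B_p$, with the following property. Suppose that $S''\subset S^{\rho_p}$ and that $\Psi$ is $\rho_p$-close to the inclusion in $C^1$. Let $I$ be a chord of $B_p$ which passes within $\rho_p$ of $p$ and makes an angle less than $\rho_p$ with $I_p$. Then $\Psi(\mathcal D_p)$ is a graph in the direction of $I$, we have $I\cap S_1\subset\Psi(\Int\mathcal D_p)$, and the ends of $I$ are within $\e$ of those of $I_p$.

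Cover $\Gamma(S)$ by finitely many balls of center $p$ and radius $\rho_p/2$. Take $\rho$, and the changes of the second step, small compared with these radii. Then each $P_j$ is within $\rho_p$ of one of these centers $p$. With $B_j=B_p$, an open set of directions $d_j$ satisfies (b), (P2) and $I_V\cap S_1=\{V\}$.

The chords of a single $P_j$ lie on distinct parallel lines. Choose the $d_j$ one after another. For a vertex $V$ of $P_j$ and a chord already chosen, the directions of the lines through $V$ which meet that chord lie on a great circle. Avoiding finitely many circles, we get (P3).
\end{proof}

Now we attach the barriers. For a ball $B$, we write $\lambda B$ for the concentric ball with radius multiplied by $\lambda$.

\begin{proposition}\label{attach}
Let $S$ be a prepared piece. For every small $\e>0$ there exist $\lambda\in(1-\e,1)$ and a piece $S'=S\cup\bigcup_jE_j$, where the $E_j$ are disjoint closed disks and $E_j\cap S$ is a subarc of $P_j$, such that:
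\begin{enumerate}
\item[(a)] $E_j\subset Z_j^\e\cap\lambda B_j$, and the sphere $\partial(\lambda B_j)$ is nowhere tangent to $E_j$;
\item[(b)] $\Gamma(S')\subset\bigcup_j\big(E_j\cap\partial(\lambda B_j)\big)$;
\item[(c)] there is a homeomorphism $S\to S'$ which is the identity outside $\bigcup_jP_j^\e$ and maps $S\cap P_j^\e$ into $Z_j^\e$.
\end{enumerate}
Suppose, in addition, that $d(S)>L$, that $L+\ell\le D$, and that both ends of every chord $I_V$ are at distance at least $\ell$ from $V$. Then $d(S')>L+\ell$ for small $\e$.
\end{proposition}
\begin{proof}
Take orthonormal coordinates with $d_j$ vertical. A compact neighbourhood of $P_j$ in $S$ is the graph of a saddle function on a domain $\Omega_j$. This function is affine on the projected edges of $P_j$. Apply Proposition \ref{barrier}, with an error much smaller than $\e$, and let $\mathcal G_j$ be the new graph over the domain $R$. By part (b) of that proposition, $\mathcal G_j\cap B_j\subset Z_j^\e$.

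By Sard's theorem, choose $\lambda\in(1-\e,1)$ such that, for all $j$, the sphere $\partial(\lambda B_j)$ is transversal to $\mathcal G_j$ and to the smooth arcs of its boundary, and misses its corners. For small $\e$ we have $P_j\subset\Int\lambda B_j$. Let $E_j$ be the component of $\mathcal G_j\cap\lambda B_j$ which contains the arc over $P'$.

It is a compact domain of the disk $\mathcal G_j$, and it has no holes. Indeed, a hole would be a subdisk of $\mathcal G_j$ with boundary on the sphere and with points outside the ball. The distance to the center would have an interior maximum on it, where the curvature would be positive. So $E_j$ is a disk.

For small $\e$ the sets $Z_j^\e$ are disjoint, and $Z_j^\e\cap S$ lies in the graph over $\Omega_j$. Since $R\cap\Omega_j=P'$, the disk $E_j$ meets $S$ only along its attaching arc. Thus $S'$ is embedded. It extends to an immersed open surface of negative curvature, which is embedded near the compact set $S'$. Hence $S'$ is a piece and (a) holds. For (c), stretch a thin half-disk of $S$ along the attaching arc onto its union with $E_j$.

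Let us prove (b). Put $Z=S\cup\bigcup I_V$. Each chord is attached at a single point, so $Z[D]\cap S=S[D]$. By (P1), the closure $\Phi$ of $\partial S\setminus\bigcup P_j$ is disjoint from $Z[D]$. As $S'\subset Z^\e$, Lemma \ref{reach} shows that $S'[D]$ misses a fixed neighbourhood $W$ of $\Phi$ when $\e$ is small.

For small $\e$, the set $W$ contains $\partial S\cap\partial S'$ and the lateral sides of the $\mathcal G_j$. So every point of $\partial S'$ lies in $W$, or on some $E_j\cap\partial(\lambda B_j)$, or over one of the outer arcs $\beta$. A path from $A$ to a point of the third kind ends with a path in $\mathcal G_j$ from $P'$ to $\beta$, whose length exceeds $D$. This gives (b).

Finally, under the additional hypotheses, $Z[L+\ell]$ contains no end of a chord. By Lemma \ref{reach}, $S'[L+\ell]$ misses a fixed neighbourhood of these ends for small $\e$. By (a) and (b), that neighbourhood contains $\Gamma(S')$ for small $\e$. Since $L+\ell\le D$, we conclude that $S'[L+\ell]\cap\partial S'=\emptyset$.
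\end{proof}

We can now prove the main technical result. The point is that the length $\ell$ gained in Proposition \ref{attach} does not depend on how complicated the piece is.

\begin{proposition}\label{main}
Let $S$ be a piece, $A\subset\Int S$ a nonempty compact set, and $D,\e>0$. There exist a piece $S^*$ and a homeomorphism $S\to S^*$, which is the identity on $A$ and moves points by less than $\e$, such that the intrinsic distance from $A$ to $\partial S^*$ is greater than $D$.
\end{proposition}
\begin{proof}
All the changes below are made close to the boundary, so that they do not affect $A$. If $\Gamma$ is empty at some stage, we stop.

\medskip\noindent\textbf{1.} \emph{Taking $\Gamma$ onto spheres.} For $p\in\Gamma(S)$, let $B_p$ be a ball centered at $p$, of diameter less than $\e/4$, so small that its diameter $I_p$ normal to $S$ is free at $p$. Proposition \ref{prepare} gives a prepared piece $S_1$, with displacement less than $\e/4$.

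Let $e$ be an end of one of its chords $I_V$. Denote by $O_e$ and $\varrho_e$ the center and the radius of the corresponding ball $B_j$, and consider the open cap
$$
U_e=\{x\in\R^3:\ |x-O_e|<\varrho_e+\kappa,\ \ \langle x-O_e,e-O_e\rangle>\varrho_e(\varrho_e-\kappa)\}.
$$
It is a neighbourhood of $e$ which shrinks to $e$ as $\kappa\to0$. Fix $\kappa>0$ so that the caps have disjoint closures and diameters less than $\e/4$, and so that $\overline{U_e}$ misses $S_1$ and all the chords other than $I_V$.

Apply Proposition \ref{attach} with a small error. The displacement is less than $\e/2$, and the new piece, which we call $S$ again, has the following property for certain radii $r_e\le\varrho_e$:
\begin{quote}
$(*)$ $S\cap U_e$ lies in the closed ball of center $O_e$ and radius $r_e$. Every point of $\Gamma(S)$ lies in some $U_e$, on the boundary of that ball, and the two surfaces are not tangent there.
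\end{quote}

\noindent\textbf{2.} \emph{Tangent steps.} Choose $n$ so large that $\ell=D/n$ satisfies
\begin{equation}\label{pyth}
\varrho_e^2+4n\ell^2<(\varrho_e+\kappa)^2\qquad\mbox{for all }e.
\end{equation}
Suppose that, for some $0\le i<n$, the piece $S$ satisfies $(*)$ together with
\begin{equation}\label{ind}
r_e^2\le\varrho_e^2+4i\ell^2,\qquad d(S)>i\ell.
\end{equation}
This is the case for $i=0$.

For $p\in\Gamma(S)\cap U_e$, let $B_p$ be the ball of center $O_e$ and radius $\sqrt{r_e^2+4\ell^2}$. Its chords tangent at $p$ to the sphere of radius $r_e$ have midpoint $p$ and length $4\ell$. One of them is orthogonal to $e-O_e$, and by (\ref{pyth}) it lies in $U_e$. Since $S$ is not tangent to the sphere, an arbitrarily small rotation of this chord in the tangent plane of the sphere makes it transversal to $S$. Let $I_p$ be the rotated chord. As $\Gamma(S)\cap U_e$ is compact, we can keep all these chords in a compact subset of $U_e$. By $(*)$, $I_p$ is free at $p$.

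Apply Propositions \ref{prepare} and \ref{attach} with sufficiently small errors. Each $Z_j$ lies in its cap $U_e$, and the ends of the chords are at distance greater than $\ell$ from the vertices. So the new piece satisfies $(*)$ with radii $\lambda\sqrt{r_e^2+4\ell^2}$, and (\ref{ind}) with $i+1$ in place of $i$. The homeomorphism from the old piece to the new one is the identity outside the caps, and maps $S\cap U_e$ into $U_e$.

After $n$ steps we have $d(S)>D$. These steps together move points by less than $\e/4$, which completes the proof.
\end{proof}

\section{A Nadirashvili type theorem for embeddings.}

We are ready to answer the question stated in the introduction.

\begin{theorem}\label{t1}
Let $S\subset\R^3$ be a compact connected smooth embedded surface with boundary, of negative Gaussian curvature. Let $A\subset\Int S$ be compact and $\e>0$. Then there exists a topological embedding $\phi:S\to\R^3$ such that
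\begin{enumerate}
\item[(a)] $\phi(p)=p$ for $p\in A$, and $|\phi(p)-p|<\e$ for all $p\in S$;
\item[(b)] $\phi(\Int S)$ is a complete smooth embedded surface, with negative Gaussian curvature at every point.
\end{enumerate}
In particular, every ball of $\R^3$ contains a Jordan curve spanned by a complete embedded disk of negative curvature.
\end{theorem}
\begin{proof}
The surface $S$ extends slightly beyond its boundary, so it is a piece. Let $S_0=S$, let $\phi_0$ be the inclusion, and let $C_0\supset A$ be a nonempty compact subset of $\Int S$.

Suppose that a homeomorphism $\phi_n$ from $S$ onto a piece $S_n$, and a compact set $C_n\subset\Int S$, are given. Choose $\e_n>0$, with $\e_0\le\e/2$ and $\e_n\le\e_{n-1}/2$, such that
\begin{equation}\label{inj}
|\phi_n(p)-\phi_n(q)|>5\e_n\qquad\mbox{whenever }|p-q|\ge\frac1{n+1}.
\end{equation}
Proposition \ref{main} gives a homeomorphism $\phi_{n+1}$ from $S$ onto a piece $S_{n+1}$ such that $\phi_{n+1}=\phi_n$ on $C_n$, $|\phi_{n+1}-\phi_n|<\e_n$, and $\partial S_{n+1}$ is at intrinsic distance greater than $n$ from $\phi_n(C_n)$.

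Choose a compact set $C_{n+1}\subset\Int S$ which contains $S\setminus(\partial S)^{1/(n+1)}$ and satisfies
\begin{equation}\label{ball}
\{x\in S_{n+1}:\ \operatorname{dist}_{S_{n+1}}(x,\phi_n(C_n))\le n\}\subset\phi_{n+1}(\Int C_{n+1}).
\end{equation}

The maps $\phi_n$ converge uniformly to a map $\phi$ with $|\phi-\phi_n|<2\e_n$, and (a) holds. By (\ref{inj}), $\phi$ is injective, so it is a topological embedding of the compact set $S$. The sets $\Int C_n$ exhaust $\Int S$, and $\phi=\phi_n$ on $C_n$. Hence $\phi(\Int S)$ is a saddle surface.

By (\ref{ball}), a path in this surface which starts in $\phi(C_0)$ and has length at most $n$ cannot leave the compact set $\phi(C_{n+1})$. Therefore, the surface is complete. For the last assertion, start with a small disk in the graph $z=xy$.
\end{proof}

In order to prescribe the topology, we only need to add bands.

\begin{lemma}\label{band}
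Let $S\subset\Sigma$ be a piece, and let $c$ be a smooth arc in $\R^3$ which meets $S$ only at its ends. Suppose that near these ends $c$ lies in $\Sigma$ and leaves $S$ transversally at smooth boundary points. Then a band, twisted or untwisted as we wish, can be attached to $S$ in any neighbourhood of $c$ so that the result is a piece.
\end{lemma}
\begin{proof}
Take a unit normal field $N$ along $c$ which is normal to $\Sigma$ near both ends. The signs at the two ends can be chosen freely, and they decide the twisting. Near the ends $N'\ne0$, since the shape operator of $\Sigma$ is invertible.

We can achieve $N'\ne0$ everywhere by a small perturbation away from the ends. First, make the curvature of $c$ nonzero on the middle part. There, write $N=\cos\theta\,{\bf n}+\sin\theta\,{\bf b}$ in the Frenet frame. Then $N'=0$ means $\cos\theta=0=\theta'+\tau$, where $\tau$ is the torsion. If $\theta(s)$ is replaced by $\theta(s)+a_0+a_1s$, these two equations have no common solution unless $(a_0,a_1)$ lies on one of countably many smooth curves. We choose a small pair outside these curves and cut off the perturbation near the ends.

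With $s$ the arc length, consider
$$
\psi(s,t)=c(s)+t\,c'(s)\times N(s)+\tfrac12\,t^2g(s,t)\,N(s).
$$
Its second fundamental form at $t=0$ is $e\,ds^2+2f\,ds\,dt+g\,dt^2$, where $e,f$ do not depend on $g$ and $e^2+f^2=|N'|^2>0$. The condition $eg<f^2$ is convex in $g$, and it holds for $g=-e$. Near the ends it also holds for the function $g$ with which $\psi$ parametrizes $\Sigma$. We join these choices by a partition of unity in $s$ and take $|t|$ small.
\end{proof}

\begin{theorem}\label{t2}
Every connected noncompact surface $M$ without boundary, orientable or not and of finite or infinite topology, admits a complete smooth embedding of negative Gaussian curvature into the open unit ball of $\R^3$.
\end{theorem}
\begin{proof}
We use a canonical exhaustion of $M$ (see \cite[Chapter I]{AS} and \cite{Ri}). It consists of compact connected surfaces $M_n\subset\Int M_{n+1}$, with $M_0$ a disk, such that each component of $M_{n+1}\setminus\Int M_n$ meets $M_n$ in exactly one circle and has at least one further boundary circle. Thus $M_{n+1}$ is homeomorphic to $M_n$ with finitely many bands attached near one point of each boundary circle. The homeomorphism can be taken to be the identity on any given compact subset of $\Int M_n$.

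We construct homeomorphisms $\phi_n$ from $M_n$ onto pieces $S_n$ in the open unit ball, and compact sets $C_n\subset\Int M_n$. Start with a small disk $S_0$ and with $M_{-1}=C_{-1}=\emptyset$. Suppose that $\phi_n$ and $C_{n-1}$ are given, and that $\partial S_n$ is at intrinsic distance greater than $n$ from $\phi_n(C_{n-1})$.

Choose $0<\e_n\le\e_{n-1}/2$ such that $(\partial S_n)^{3\e_n}$ lies in the ball and misses $\phi_n(C_{n-1})$. Choose a nonempty $C_n\supset M_{n-1}$ so large that $\phi_n(\Int C_n)$ contains $S_n\setminus(\partial S_n)^{\e_n/2}$ and all the points at intrinsic distance at most $n$ from $\phi_n(C_{n-1})$.

The complement of $S_n$ in a small ball around a smooth boundary point is connected. So, by Lemma \ref{band}, we can attach the required bands along disjoint arcs inside $(\partial S_n)^{\e_n/2}$. Then we apply Proposition \ref{main} with $A=\phi_n(C_n)$, $D=n+1$ and error $\e_n/2$. This gives $\phi_{n+1}:M_{n+1}\to S_{n+1}$ with
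$$
\phi_{n+1}=\phi_n\ \mbox{ on }C_n,\qquad\phi_{n+1}(M_{n+1}\setminus C_n)\subset(\partial S_n)^{\e_n}.
$$

Define $\phi:M\to\R^3$ by $\phi=\phi_n$ on $C_n$. It is continuous and injective, with values in the ball. In addition, $\phi(M\setminus C_n)\subset(\partial S_n)^{2\e_n}$, and this set is at positive distance from $\phi(C_{n-1})$. So $\phi$ is a topological embedding. As in Theorem \ref{t1}, its image is a complete saddle surface. Since homeomorphic smooth surfaces are diffeomorphic, the result follows.
\end{proof}

\begin{corollary}
Every connected noncompact surface without boundary admits a complete smooth embedding of negative extrinsic curvature into any ball of $\HH^3$ or $\Sp^3$. In particular, every ball of $\HH^3$ contains a complete embedded disk with Gaussian curvature $K<-1$.
\end{corollary}
\begin{proof}
The Klein model of $\HH^3$ and the central projection of $\Sp^3$ identify a small closed ball with a Euclidean ball, taking geodesics to straight lines. Such a map multiplies the second fundamental form of any surface by a positive function, so it preserves the sign of the extrinsic curvature. It is bi-Lipschitz, so it preserves completeness. The last assertion follows from the Gauss equation.
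\end{proof}

The conclusion $K<0$ in Theorems \ref{t1} and \ref{t2} cannot be improved by a uniform bound on either side. Indeed, a complete bounded surface of negative curvature in $\R^3$ has $\sup K=0$ by \cite{Ef}, and $\inf K=-\infty$ by \cite{JK}.

Two questions remain. The first is whether a complete disk of negative curvature can be \emph{properly} embedded in an open ball. The second is whether the theorems hold for the extrinsic curvature in $\HH^2\times\R$ and $\Sp^2\times\R$. For that, one would need a version of Lemma \ref{harm} for graphs in the direction of a horizontal geodesic, along which the ambient curvature is not isotropic.

\end{document}
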